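\documentclass{article}
\usepackage[a4paper,margin=3.2cm]{geometry}
\usepackage{mathtools,amsthm,amssymb}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\hc}{\hat{c}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\ev}{\mathrm{ev}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Spec}{Spec}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\ip}{\langle}{\rangle}
\numberwithin{equation}{section}

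\title{The paramagnetic inequality and the spectrum of magnetic Dirac operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Hogreve, Schrader and Seiler conjectured in 1978 that a magnetic field can only raise the partition function, and lower the ground state energy, of a particle of spin $\frac12$ in an electric potential $V$. Avron and Simon found a $V$ for which this fails. We prove the inequality for the partition function when $V$ is zero or harmonic, in every dimension and also for non-abelian fields. For potentials with a bound state we determine exactly when the ground state inequality holds: the logarithm of the field-free ground state has to be superharmonic on every plane. In particular, every non-zero magnetic field lowers the ground state energy of hydrogen. We also prove the conjecture of Helffer, Nourrigat and Wang that a magnetic Dirac operator never has compact resolvent, and show that a scalar potential cannot open a gap for the massless Dirac operator in dimensions two and three. The proofs use the index of an auxiliary operator that is coercive at infinity whatever the field is.

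\medskip\noindent
\textbf{MSC Classification:} Self-adjoint operators in quantum theory [81Q10], Estimates of eigenvalues [35P15], Index theory [58J20], Fredholm operators [47A53].
\end{abstract}

\tableofcontents

\section{Introduction}

For a spinless particle, a magnetic field never lowers the ground state energy and never raises the partition function \cite{Si76}. For a particle of spin $\frac12$ the Hamiltonian is the Pauli operator $D_A^2+V$, where $D_A$ is the magnetic Dirac operator, and the spin works against this diamagnetic effect. With the fermion determinant of gauge theory in mind, Hogreve, Schrader and Seiler \cite{HSS} conjectured that the spin always wins, so that both inequalities are reversed. Lieb proved the ground state inequality for constant fields (see \cite{AHS}), and Avron and Seiler \cite{ASe} treated some further special fields. Avron and Simon \cite{ASi} then disproved the general statement, using a potential $V$ that exposes the particle to the Aharonov--Bohm effect.

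This leaves the problem of deciding for which $V$ the conjecture is true. The basic cases are $V=0$, which is the one that governs the determinant, and the Coulomb potential. The bound on the determinant itself, an average of the conjecture over all temperatures, was obtained in a lattice regularization by Brydges, Fr\"ohlich and Seiler \cite{BFS}. We know of no earlier proof of the conjecture for general fields in either case.

In this paper we prove the partition function inequality for $V=0$ and for harmonic $V$, and we characterize the potentials that satisfy the ground state inequality. The Coulomb potential is one of them.

Our starting point is the treatment of index theory on non-compact spaces by Fries \cite{Fr}, which builds on Bunke \cite{Bu}. There, an operator is shown to be left-Fredholm exactly when it is coercive at infinity, and indices are compared through local, relatively compact changes of the operator. We couple the magnetic field to Witten's deformation \cite{Wi} of the de Rham operator. The resulting operator is coercive at infinity with a constant that does not depend on the field. Comparison with the harmonic oscillator then shows that no field can remove its kernel.

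That an index can bound Dirac eigenvalues from above, uniformly in the gauge field, is an idea of Vafa and Witten \cite{VW}. Their bounds do not have the constants needed here. A sharp bound of this kind for metrics on the sphere is due to Herzlich \cite{He}.

To state the results, let $d\geq2$ and let $\gamma_1,\dots,\gamma_d$ be Hermitian matrices acting irreducibly on a space $S$, with $\gamma_j\gamma_k+\gamma_k\gamma_j=2\delta_{jk}$. We consider
\[
 D_W=-i\gamma\cdot\nabla+W
\]
on functions with values in $S\otimes\bC^N$. Throughout, $W$ is Hermitian with entries in $L^q_\loc$ for some $q>d$. We call $W$ \emph{odd} if $W=\sum_I\gamma_I\otimes W_I$, where each $\gamma_I$ is a product of an odd number of the $\gamma_j$. The main example is a gauge potential $W=-\sum_j\gamma_j\otimes A_j$ with Hermitian $A_j$, and we then write $A$ in place of $W$. Ordinary magnetic fields correspond to $N=1$. If $d$ is odd, then $\gamma_1\cdots\gamma_d$ is a scalar and every $W$ is odd.

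For $V\geq0$, the operator $D_W^2+V$ is defined by closing its quadratic form on $C_c^\infty$.

\begin{theorem}\label{thm:trace}
Let $W$ be an odd potential on $\bR^d$ and let $t>0$.
\begin{enumerate}
\item If $V(x)=\sum_j\omega_j^2x_j^2$ with all $\omega_j>0$, then
\[
 \Tr e^{-t(D_W^2+V)}\geq\Tr e^{-t(D_0^2+V)}=\frac{N\dim S}{\prod_j2\sinh(t\omega_j)},
\]
where the left side may be infinite.
\item If $W$ is $C^1$ and $\abs{W}+\abs{\nabla W}\lesssim(1+\abs{x})^{-d-1}$, then $e^{-tD_W^2}-e^{-tD_0^2}$ is of trace class and
\[
 \Tr\bigl(e^{-tD_W^2}-e^{-tD_0^2}\bigr)\geq0.
\]
\end{enumerate}
\end{theorem}

The proof occupies Section~\ref{sec:trace}. A version with $V=0$ for periodic and random fields is given in Example~\ref{ex:homogeneous}.

For the ground state energy we work in one of two settings.
\begin{enumerate}
\item[(I)] $\Omega=\bR^d$. The real function $V$ is in $L^p_\loc$ for some $p>d/2$ and is smooth outside a compact set of measure zero, and $E_0<\liminf_{\abs{x}\to\infty}V(x)$.
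\item[(II)] $\Omega\subseteq\bR^d$ is a bounded connected open set with smooth boundary, and $V\in C^\infty(\overline\Omega)$ is real.
\end{enumerate}
Here $E_0=E(0,V)$, where
\[
 E(W,V)=\inf\Bigl\{\norm{D_W\psi}^2+\int V\abs{\psi}^2:\psi\in C_c^\infty(\Omega;S\otimes\bC^N),\ \norm{\psi}=1\Bigr\}.
\]
In both settings $E_0$ is a simple isolated eigenvalue of $-\Delta+V$. Its normalized eigenfunction $u$ is positive and continuous, lies in $W^{2,p}_\loc$, and tends to zero at infinity or at the boundary. We write $u=e^{-f}$, so that
\begin{equation}\label{eq:riccati}
 \abs{\nabla f}^2-\Delta f=V-E_0 .
\end{equation}
A function $f\in W^{2,1}_\loc$ is called \emph{$2$-convex} if the sum of the two smallest eigenvalues of $\Hess f$ is non-negative almost everywhere, and \emph{strictly $2$-convex} if this sum is positive almost everywhere. For smooth $f$, being $2$-convex means being subharmonic on every affine plane.

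\begin{theorem}\label{thm:ground}
In the settings \textup{(I)} and \textup{(II)} the following are equivalent:
\begin{enumerate}
\item $E(A,V)\leq E_0$ for every $A\in C_c^\infty(\bR^d;\bR^d)$;
\item $E(W,V)\leq E_0$ for every odd potential $W$ on $\Omega$;
\item $f$ is $2$-convex and $H^1(\Omega;\bR)=0$.
\end{enumerate}
If these hold and $f$ is strictly $2$-convex, then $E(A,V)<E_0$ for every $A\in L^q_\loc(\Omega;\bR^d)$ with $\rd A\neq0$.
\end{theorem}

Theorem~\ref{thm:ground} is proved in Section~\ref{sec:ground}. It reduces a statement about all magnetic fields to a pointwise test on one scalar function. We do not know whether the same test decides the partition function inequality for potentials other than those in Theorem~\ref{thm:trace}.

Since the first part of Theorem~\ref{thm:trace} and Theorem~\ref{thm:ground} put no restriction on the growth of $W$, the method also answers two questions about essential spectra. Helffer, Nourrigat and Wang \cite{HNW} showed, under conditions on the derivatives of the field, that magnetic Dirac operators in dimensions two and three do not have compact resolvent. They conjectured that this holds for all fields. Schmidt and Umeda \cite{SU} asked whether a massless Dirac operator with a scalar potential can have a spectral gap, and excluded this when, for instance, the potential is nearly constant on a sequence of large regions.

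\begin{theorem}\label{thm:spectrum}
Let $W$ be a potential on $\bR^d$.
\begin{enumerate}
\item If $W$ is odd, then $0$ is in the essential spectrum of $D_W$.
\item If $d$ is odd, or if $d\equiv2\pmod 4$ and $W$ is a real scalar function, then $\Spec D_W=\bR$.
\end{enumerate}
\end{theorem}

The square of a magnetic Dirac operator with mass $m$ is a sum of copies of $D_A^2+m^2$, so the first part proves the conjecture of \cite{HNW}. By the second part, for every magnetic field on $\bR^3$ the Pauli operator has spectrum $[0,\infty)$ and the Dirac operator has spectrum $(-\infty,-m]\cup[m,\infty)$. For smooth gauge potentials these statements can also be extracted from Roe's coarse index theory \cite{Roe}, although we have not seen this conclusion drawn. In the case $d\equiv2\pmod4$ we use the mod $2$ index of \cite{AtS}, whose relevance to a single Dirac cone is known in physics \cite{NKR}. The method says nothing about scalar potentials when $4$ divides $d$.

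We proceed in the following order.

In Section~\ref{sec:examples} we apply the theorems to atoms, molecules, bounded domains and determinants.

In Section~\ref{sec:trace} we introduce the auxiliary operator, compute its index and prove Theorem~\ref{thm:trace}.

In Section~\ref{sec:ground} we prove Theorem~\ref{thm:ground}, by gluing in one direction and by rapidly oscillating fields in the other.

In Section~\ref{sec:spectrum} we prove Theorem~\ref{thm:spectrum}.

\section{Examples}\label{sec:examples}

The later sections do not depend on this one.

\subsection{Atoms and molecules}

\begin{example}
Let $d=3$ and $V=-Z/r$, where $r=\abs{x}$. Then $E_0=-Z^2/4$ and $f=Zr/2$ up to a constant. The eigenvalues of $\Hess f$ are $0$, $Z/2r$ and $Z/2r$, so $f$ is strictly $2$-convex. Hence
\[
 E(A,-Z/r)<-Z^2/4
\]
for every non-zero magnetic field.
\end{example}

\begin{example}
More generally, let $V$ be radial, smooth for $r>0$ and as in (I). Put $k(r)=r^2(E_0-V(r))$, and assume that $k'$ is positive up to some radius and negative after it. This covers $-Zr^{-\alpha}$ for $0<\alpha<2$, the powers $r^\alpha$ for $\alpha>0$, and the Yukawa potentials that have a bound state. We claim that $f$ is strictly $2$-convex.

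With $y=rf'$, equation \eqref{eq:riccati} reads $ry'=y^2-(d-2)y+k$. It follows that
\[
 m\coloneqq r^{d-1}u^2y'=r^d(u')^2+(d-2)r^{d-1}uu'+r^d(E_0-V)u^2
\]
satisfies $m'=r^{d-2}u^2k'$. Thus $m$ first increases and then decreases. Since $u$ has finite energy, $m/r$ is integrable on $(0,\infty)$, where Hardy's inequality handles the middle term for $d\geq3$. So $m$ tends to zero at both ends, and $y'>0$. As $f$ is bounded near the origin, $y(0+)=0$ and $y>0$. A sum of two eigenvalues of $\Hess f$ equals $y'/r$ or $2y/r^2$, which proves the claim.
\end{example}

\begin{example}
A $2$-convex function is subharmonic. By \eqref{eq:riccati}, paramagnetism therefore fails if $u$ has a critical point near which $V$ is smooth and larger than $E_0$. Take the one-electron molecule
\[
 V(x)=-\frac{Z}{\abs{x-a}}-\frac{Z}{\abs{x+a}}
\]
in $\bR^3$. Its ground state is even, so the origin is critical, and $E_0\leq-Z^2/4$. If $\abs{a}>8/Z$, then some smooth compactly supported magnetic field raises the ground state energy.
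\end{example}

\subsection{Convex potentials and planar domains}

\begin{example}
If $\Omega$ and $V$ are convex, then $f$ is convex by a theorem of Brascamp and Lieb \cite{BL}. So $E(W,V)\leq E_0$ for all odd $W$.
\end{example}

\begin{example}
Let $d=2$ and $V=0$ in setting (II). Then $\Delta f=\abs{\nabla f}^2+E_0>0$, whatever the shape of $\Omega$. On a simply connected planar domain, every non-zero magnetic field therefore puts the Dirichlet Pauli operator's ground state energy strictly below that of the Dirichlet Laplacian. The field may change sign.
\end{example}

\subsection{Determinants and homogeneous fields}

\begin{example}
With mass $m>0$ and proper time cutoff $\epsilon>0$, the logarithm of the normalized fermion determinant is
\[
 -\frac12\int_\epsilon^\infty\Tr\bigl(e^{-tD_A^2}-e^{-tD_0^2}\bigr)e^{-tm^2}\,\frac{\rd t}{t}.
\]
For gauge potentials as in the second part of Theorem~\ref{thm:trace} the integrand is non-negative. So the determinant is at most one in every dimension, and it is monotone in $m$ and in $\epsilon$.
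\end{example}

\begin{example}\label{ex:homogeneous}
Let $W$ be a periodic or random odd potential. Assume that the expectation of the measure $O\mapsto\Tr(1_Oe^{-tD_W^2}1_O)$ is $\bZ^d$-invariant, with mass $z(t)$ per unit cell. Put $g=e^{-t\omega^2\abs{x}^2/2}$. The Golden--Thompson inequality and Theorem~\ref{thm:trace} give
\[
 \Tr\bigl(ge^{-tD_W^2}g\bigr)\geq N\dim S\,(2\sinh t\omega)^{-d}.
\]
As $\omega\to0$, the expectation of the left side is $z(t)(\pi/t\omega^2)^{d/2}(1+o(1))$. Hence $z(t)\geq N\dim S\,(4\pi t)^{-d/2}$, which is the value for $W=0$.
\end{example}

\subsection{Relativistic hydrogen}

\begin{example}
Let $d=3$, $0<\nu<1$ and $\lambda_0=\sqrt{1-\nu^2}$. Following \cite{DEL}, where constant fields are studied, the lowest level of the magnetic Dirac--Coulomb operator of mass one is the infimum of those $\lambda>-1$ for which
\[
 \mathfrak q_\lambda(\psi)=\int\frac{\abs{D_A\psi}^2}{1+\lambda+\nu/r}+\Bigl(1-\lambda-\frac\nu r\Bigr)\abs{\psi}^2
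\]
takes a negative value on $C_c^\infty$. For $A=0$ this level is $\lambda_0$. We use Lemma~\ref{lem:cross} and Proposition~\ref{prop:kernel} to show that it is at most $\lambda_0$ for every $A$.

Put $w=(1+\lambda_0+\nu/r)^{-1}$, $g_0=\nu/(1+\lambda_0)$ and $g=g_0(1-(\epsilon/r)^{\lambda_0})_+$. Then $rg'\leq\lambda_0(g_0-g)$, and
\[
 \nu g^2-2g+\nu=\nu(g_0-g)(g_0^{-1}-g)\geq2\lambda_0(g_0-g).
\]
Consequently,
\begin{align*}
 \frac{g^2}{w}-g'-\frac{2g}{r}-\Bigl(1-\lambda_0-\frac\nu r\Bigr)
 &=\frac{\nu g^2-2g+\nu-rg'}{r}-(1+\lambda_0)(g_0^2-g^2)\\
 &\geq(g_0-g)\Bigl(\frac{\lambda_0}{r}-2\nu\Bigr)\geq-C\epsilon^{\lambda_0}.
\end{align*}
Let $f$ be radial with $f'=g/w$. It is $2$-convex because $rf'$ is non-negative and non-decreasing, and at infinity $f'\to\nu$ and $\Delta f\to0$. Proposition~\ref{prop:kernel} gives even forms $\psi_n\in C_c^\infty$ of norm one with $F_{A,\nabla f}\psi_n\to0$. Expand $\int w\abs{F_{A,\nabla f}\psi_n}^2$ and apply Lemma~\ref{lem:cross} to $w\nabla f=gx/r$, which is the gradient of a convex function. As $w$ is bounded, we obtain
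\[
 \int w\abs{\cD_A\psi_n}^2+\Bigl(\frac{g^2}{w}-g'-\frac{2g}{r}\Bigr)\abs{\psi_n}^2\leq o(1).
\]
Splitting $\psi_n$ into spinors and letting $\epsilon\to0$ shows that the infimum of $\mathfrak q_{\lambda_0}$ on unit vectors is at most zero. Finally, $\mathfrak q_\lambda(\psi)\leq\mathfrak q_{\lambda_0}(\psi)-(\lambda-\lambda_0)\norm{\psi}^2$ for $\lambda>\lambda_0$.
\end{example}

\section{The paramagnetic inequality for partition functions}\label{sec:trace}

\subsection{Preliminaries for Fredholm operators and Clifford modules}

Multiplication by a compactly supported $L^q$ function, $q>d$, is compact from $H^1$ to $L^2$. It follows that a constant coefficient Dirac operator on $\bR^d$ plus a Hermitian $L^q_\loc$ potential is essentially self-adjoint on $C_c^\infty$. Indeed, let $\psi$ be in the maximal domain and let $\eta$ be a cutoff function. The Kato--Rellich theorem for the truncated potential gives $\eta\psi\in H^1$, and $\eta(x/R)\psi\to\psi$ in the graph norm. On any open set $\Omega$, the closure of such an operator from $C_c^\infty(\Omega)$ has its domain in $H^1_\loc$.

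An operator is \emph{left-Fredholm} if it has closed range and finite dimensional kernel. We use the following two results, which are the Hilbert space cases of \cite[Theorem 1.4]{Fr} and \cite[Lemmas 3.3 and 3.4]{Fr}.
\begin{enumerate}
\item[(F1)] Let $T$ be a closed densely defined operator between spaces of $L^2$-sections on $\Omega$, with domain in $H^1_\loc$. Suppose that each $a\in C_c^\infty(\Omega)$ preserves the domain and that $[T,a]$ is compact from the domain. Then $T$ is left-Fredholm if and only if it is \emph{coercive at infinity}. This means that $\norm{\psi}\lesssim\norm{T\psi}$ for all $\psi$ in a core that are supported outside a fixed compact set.
\item[(F2)] Adding to a closed operator an operator that is compact from its domain preserves the domain, the cores, the Fredholm property and the index.
\end{enumerate}
By Rellich's theorem, all our first order operators satisfy the hypotheses of (F1).

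Let $\Lambda=\Lambda^*\bC^d\otimes\bC^N$, let $\Lambda^\ev$ be its even part, and let $\Gamma$ be $+1$ on even and $-1$ on odd forms. Write $\varepsilon_j$ for exterior multiplication by $\rd x_j$ and $\iota_j$ for its adjoint, and put
\[
 c_j=\varepsilon_j-\iota_j,\qquad \hc_j=\varepsilon_j+\iota_j .
\]
These $2d$ real unitary matrices anticommute with each other and with $\Gamma$. The $c_j$ are skew-Hermitian and the $\hc_j$ are Hermitian.

An odd potential $W$ comes from a unique Hermitian element of the odd part of the Clifford algebra tensored with $M_N(\bC)$, since the spinor representation is injective on the odd part. Substituting $ic_j$ for $\gamma_j$ lets $W$ act on $\Lambda$, and we set
\[
 \cD_W=\sum_jc_j\partial_j+W .
\]
This operator anticommutes with $\Gamma$ and with every $\hc_j$. Each irreducible Clifford module is isomorphic to $S$, possibly after changing the signs of all the $\gamma_j$. Hence a constant unitary matrix identifies $\cD_W$ with a direct sum of $2^d/\dim S$ operators, each equal to $D_W$ or $-D_W$.

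For a real vector field $X\in L^q_\loc$ we write $\hc(X)=\sum_kX_k\hc_k$. The auxiliary operator is
\[
 F_{W,X}=\cD_W+\hc(X).
\]
For a function $f$ with second derivatives $f_{jk}$, we put $Q_f=2\sum_{j,k}f_{jk}\varepsilon_j\iota_k$. In an orthonormal basis that diagonalizes $\Hess f$, the matrix $Q_f$ multiplies $\rd x_I$ by twice the sum of the eigenvalues with indices in $I$. Thus $Q_f\geq0$ on $\Lambda^\ev$ if $f$ is $2$-convex. If $f$ is strictly $2$-convex, then almost everywhere the kernel of $Q_f$ on $\Lambda^\ev$ consists of the forms of degree zero.

\begin{lemma}\label{lem:cross}
Let $W$ be odd, $X\in W^{1,1}_\loc\cap L^q_\loc$ and $\psi\in C_c^\infty(\Omega;\Lambda)$. Then
\begin{equation}\label{eq:cross}
 2\operatorname{Re}\ip{\cD_W\psi,\hc(X)\psi}=\sum_{j,k}\int(\partial_jX_k)\ip{\psi,c_j\hc_k\psi}.
\end{equation}
If $X=\nabla f$, the right side is $\int\ip{\psi,(Q_f-\Delta f)\psi}$, and
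\begin{equation}\label{eq:square}
 \norm{F_{W,\nabla f}\psi}^2=\norm{\cD_W\psi}^2+\int\bigl(\abs{\nabla f}^2-\Delta f\bigr)\abs{\psi}^2+\int\ip{\psi,Q_f\psi}.
\end{equation}
\end{lemma}

\begin{proof}
The Hermitian matrices $W$ and $\hc(X)$ anticommute, so $W$ does not contribute to the left side of \eqref{eq:cross}. Since $c_j\hc_k$ is Hermitian, we have pointwise
\[
 2\operatorname{Re}\ip{c_j\partial_j\psi,\hc_k\psi}=-\partial_j\ip{\psi,c_j\hc_k\psi}.
\]
Integration by parts gives \eqref{eq:cross}. By the symmetry of the Hessian,
\[
 \sum_{j,k}f_{jk}c_j\hc_k=\sum_{j,k}f_{jk}(\varepsilon_j\iota_k-\iota_j\varepsilon_k)=Q_f-\Delta f,
\]
and \eqref{eq:square} follows by expanding the square.
\end{proof}

\subsection{The index}

For $F=F_{W,X}$ on $\bR^d$, we write $\ind F$ for the index of the part of $F$ that maps even forms to odd forms. Let $X_\omega(x)=(\omega_1x_1,\dots,\omega_dx_d)$, with all $\omega_j>0$.

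\begin{lemma}\label{lem:index}
Let $W$ be odd. Assume either that $W$ and $X-X_\omega$ have compact support, or that $X=X_\omega$. Then $F_{W,X}$ has compact resolvent and $\ind F_{W,X}=N$.
\end{lemma}

\begin{proof}
By \eqref{eq:square},
\[
 F_{0,X_\omega}^2=\sum_j\bigl(-\partial_j^2+\omega_j^2x_j^2-\omega_j+2\omega_j\varepsilon_j\iota_j\bigr).
\]
This operator has discrete spectrum, and its kernel consists of the forms $e^{-\sum\omega_jx_j^2/2}\xi$ of degree zero, with $\xi\in\bC^N$. The domain of $F_{0,X_\omega}$ lies in $H^1$, so the first case follows from (F2).

In the second case put $F=F_{W,X_\omega}$, and let $F_R$ be the same operator with $W$ replaced by zero for $\abs{x}>2R$. By \eqref{eq:square},
\[
 \norm{\abs{x}\psi}\leq C(\norm{F\psi}+\norm{\psi}),
\]
with $C$ independent of $W$. The same estimate therefore holds for $F_R$. Choose a cutoff $\eta$ that equals one for $\abs{x}\leq R$, is supported in $\abs{x}<2R$, and has $\abs{\nabla\eta}\leq2/R$. Then $(F-i)^{-1}(1-\eta)$ and $(1-\eta)(F_R-i)^{-1}$ have norm $O(1/R)$. So does
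\[
 (F-i)^{-1}\eta-\eta(F_R-i)^{-1}=-(F-i)^{-1}\sum_j(\partial_j\eta)c_j\,(F_R-i)^{-1}.
\]
Thus $F_R\to F$ in the norm resolvent sense, and $F$ has compact resolvent.

Choose $a>0$ with $\pm a\notin\Spec F$. The finite rank projections $1_{(-a,a)}(F_R)$ converge in norm to $1_{(-a,a)}(F)$. Since $\ind F=\Tr(\Gamma1_{(-a,a)}(F))$, and likewise for $F_R$, we obtain $\ind F=N$.
\end{proof}

\subsection{The harmonic trap}

We now express the index as a heat supertrace and estimate its Duhamel expansion with H\"older's inequality. This estimate is familiar from entire cyclic cohomology \cite{GS}. It is sharp in our situation because a symmetry removes most of the terms.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:trace}]
Let $\cH=\cD_W^2+V$. Then
\[
 \Tr e^{-t\cH}=\frac{2^d}{\dim S}\Tr e^{-t(D_W^2+V)},
\]
and we may assume that this is finite. Put $F=F_{W,X_\omega}$ and $a_j=c_j\hc_j$. By Lemma~\ref{lem:cross},
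\[
 F^2=\cH+\sum_j\omega_ja_j .
\]
This is an equality of self-adjoint operators, since $C_c^\infty$ is a form core for both sides. Duhamel's formula gives
\begin{equation}\label{eq:duhamel}
 e^{-tF^2}=\sum_{n\geq0}(-t)^n\sum_{j_1,\dots,j_n}\omega_{j_1}\cdots\omega_{j_n}\int_{\Delta_n}
 e^{-s_0t\cH}a_{j_1}e^{-s_1t\cH}\cdots a_{j_n}e^{-s_nt\cH}\,\rd s,
\end{equation}
where the simplex $\Delta_n=\{s_i\geq0,\ \sum s_i=1\}$ has volume $1/n!$. Denote an integrand by $T$. The $a_j$ are unitary, so H\"older's inequality for Schatten norms gives
\[
 \norm{T}_1\leq\prod_i\norm{e^{-s_it\cH}}_{1/s_i}=\Tr e^{-t\cH}.
\]
In particular \eqref{eq:duhamel} converges in trace norm. On a non-zero eigenspace of $F^2$ the operator $F$ exchanges the even and odd parts. Hence Lemma~\ref{lem:index} gives
\[
 \Tr(\Gamma e^{-tF^2})=\ind F=N .
\]

The unitary $\hc_j$ commutes with $\cH$ and with $a_k$ for $k\neq j$, and it anticommutes with $a_j$ and with $\Gamma$. If $j$ occurs $n_j$ times among $j_1,\dots,j_n$, conjugation by $\hc_j$ shows that
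\[
 \Tr(\Gamma T)=-(-1)^{n_j}\Tr(\Gamma T).
\]
So only the terms with all $n_j$ odd contribute. There are $n!/\prod_jn_j!$ sequences with given $n_1,\dots,n_d$, and we conclude that
\[
 N\leq\Tr e^{-t\cH}\prod_j\ \sum_{n_j\text{ odd}}\frac{(t\omega_j)^{n_j}}{n_j!}
 =\Tr e^{-t\cH}\prod_j\sinh(t\omega_j).
\]
This is the stated inequality. The value for $W=0$ follows because $-\partial^2+\omega^2x^2$ has the eigenvalues $\omega,3\omega,5\omega,\dots$.
\end{proof}

\subsection{Removing the trap}

\begin{proof}[Proof of the second part of Theorem~\ref{thm:trace}]
Put $H_\omega=-\Delta+\omega^2\abs{x}^2$ for $0\leq\omega\leq1$, and $\rho=(1+\abs{x})^{-d-1}$. Then $D_W^2=-\Delta+Y$, where $Y=\rho\sum_{\abs{\alpha}\leq1}b_\alpha\partial^\alpha$ with bounded $b_\alpha$. By the first part, it is enough to show that
\begin{equation}\label{eq:dyson}
 e^{-t(H_\omega+Y)}-e^{-tH_\omega}=\sum_{n\geq1}(-1)^n\int_{t\Delta_n}e^{-s_0H_\omega}Ye^{-s_1H_\omega}\cdots Ye^{-s_nH_\omega}\,\rd s
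\end{equation}
is of trace class and is continuous in trace norm at $\omega=0$.

For each integer $m\geq1$ we have $\norm{\Delta^m\psi}\leq C_m\norm{H_\omega^m\psi}$, and by scaling $C_m$ does not depend on $\omega$. So, uniformly in $\omega$ and for $0<s\leq t$,
\[
 \norm{(1-\Delta)^me^{-sH_\omega}}\leq Cs^{-m},\qquad
 \norm{\partial^\alpha e^{-sH_\omega}}\leq Cs^{-1/2}\quad(\abs{\alpha}\leq1).
\]
As $\omega\to0$ we have $e^{-sH_\omega}\to e^{s\Delta}$ strongly. By interpolation, the operators in the last display and their adjoints also converge strongly.

Fix $m=d+1$. Then $\rho\,\partial^\alpha(1-\Delta)^{-m}$ is of trace class for $\abs{\alpha}\leq1$ \cite[Theorem 4.5]{Si05}. In \eqref{eq:dyson}, some $s_i$ is at least $t/(n+1)$. If $i\geq1$, insert $(1-\Delta)^{-m}(1-\Delta)^m$ between $Y$ and $e^{-s_iH_\omega}$. If $i=0$, insert $(1-\Delta)^m(1-\Delta)^{-m}$ between $e^{-s_0H_\omega}$ and the factor $\rho$ of the first $Y$. The integrand then contains a trace class factor that is independent of $\omega$. Hence it converges in trace norm as $\omega\to0$, and its trace norm is at most
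\[
 C^n(n+1)^m\prod_{l=1}^ns_l^{-1/2}.
\]
The integral of the last product over $t\Delta_n$ is $(\pi t)^{n/2}/(n/2)!$, so these bounds are summable in $n$. Dominated convergence finishes the proof.
\end{proof}

\section{A characterization of paramagnetic potentials}\label{sec:ground}

If $e^{-f}$ is the ground state, then by \eqref{eq:riccati} the first two terms on the right of \eqref{eq:square} make up the quadratic form of $\cD_W^2+V-E_0$. For $2$-convex $f$, an even form in the kernel of $F_{W,\nabla f}$ is therefore a trial state with energy at most $E_0$. We first construct such a form, and then show that $2$-convexity cannot be weakened.

\subsection{Gluing to the harmonic oscillator}

\begin{proposition}\label{prop:kernel}
Let $\Omega\subseteq\bR^d$ be open and contractible. Let $f\in W^{2,1}_\loc(\Omega)$ be $2$-convex, with $\nabla f\in L^q_\loc$ and with compact sublevel sets. Assume that, outside a compact subset of $\Omega$, the function $f$ is smooth and satisfies
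\begin{equation}\label{eq:end}
 \abs{\nabla f}\geq c>0,\qquad\Delta f\leq\tfrac32\abs{\nabla f}^2 .
\end{equation}
Then, for every odd $W$, the closure of $F_{W,\nabla f}$ on $C_c^\infty(\Omega;\Lambda^\ev)$ has a non-zero kernel.
\end{proposition}

\begin{proof}
Write $F=F_{W,\nabla f}$. Choose $t$ such that $f$ is smooth and satisfies \eqref{eq:end} on a neighborhood of $\{f\geq t\}$. For even $\psi\in C_c^\infty$ supported in $\{f>t\}$, Lemma~\ref{lem:cross} gives
\[
 2\operatorname{Re}\ip{F\psi,\hc(\nabla f)\psi}\geq\int\bigl(2\abs{\nabla f}^2-\Delta f\bigr)\abs{\psi}^2\geq\tfrac12\norm{\hc(\nabla f)\psi}^2 .
\]
So $\norm{F\psi}\geq\frac c4\norm{\psi}$ for these $\psi$, and $F$ is left-Fredholm by (F1). Suppose that its kernel is zero. Since its range is closed, there is a $\delta>0$ with
\begin{equation}\label{eq:below}
 \norm{F\psi}^2\geq\delta\norm{\psi}^2\qquad\text{for all }\psi\in C_c^\infty(\Omega;\Lambda^\ev).
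\end{equation}
We will change $F$ at infinity into an operator covered by Lemma~\ref{lem:index}, while keeping a bound of this kind.

\emph{Step 1: enlarging the vector field.} Choose $\epsilon>0$ such that $\epsilon\abs{\nabla f}^2\leq\delta/2$ on $\{t\leq f\leq t+2\}$. The solution of $y'=\epsilon+y^2/2$ with $y(t)=0$ blows up at a finite time $T$. For $M\geq2\epsilon$, define $h$ to be $0$ on $(-\infty,t]$, $\min(y,M)$ on $[t,T)$, and $M$ on $[T,\infty)$. Then $h$ is Lipschitz, $0\leq h'\leq\epsilon+h^2/2$, and $h\geq2\epsilon$ on $[t+2,\infty)$.

Let $\tilde f=G\circ f$, where $G'=1+h$. With $h$ and $h'$ evaluated at $f$,
\[
 \Hess\tilde f=(1+h)\Hess f+h'\,\nabla f\otimes\nabla f,
\]
so $Q_{\tilde f}\geq Q_f$ on even forms. On $\{f\geq t\}$ we have, by \eqref{eq:end},
\begin{align*}
 \bigl(\abs{\nabla\tilde f}^2-\Delta\tilde f\bigr)-\bigl(\abs{\nabla f}^2-\Delta f\bigr)
 &=(2h+h^2-h')\abs{\nabla f}^2-h\Delta f\\
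 &\geq\bigl(\tfrac12h^2+\tfrac12h-\epsilon\bigr)\abs{\nabla f}^2
 \geq\tfrac12c^2h^2-\tfrac12\delta,
\end{align*}
and the left side vanishes on $\{f<t\}$. By \eqref{eq:square} and \eqref{eq:below},
\begin{equation}\label{eq:inside}
 \norm{F_{W,\nabla\tilde f}\psi}^2\geq\frac\delta2\norm{\psi}^2+\frac{c^2M^2}{2}\int_{\{f\geq T\}}\abs{\psi}^2
\end{equation}
for all $\psi\in C_c^\infty(\Omega;\Lambda^\ev)$.

\emph{Step 2: extending it to $\bR^d$.} The set $K=\{f\leq T+1\}$ is a compact domain with smooth boundary, and it does not depend on $M$. The gradient flow retracts $\Omega$ onto $K$, so $K$ is contractible. Hence $\bR^d\setminus K$ is connected by Alexander duality, and the Gauss map $\nabla f/\abs{\nabla f}$ of $\partial K$ has degree $\chi(K)=1$.

Let $B$ be a large ball containing $K$. On the oriented boundary of the connected manifold $\overline{B\setminus K}$, this Gauss map and $x/\abs{x}$ define a map to $S^{d-1}$ of total degree zero. By Hopf's extension theorem \cite[Chapter 3, \S6]{GP}, it extends over $\overline{B\setminus K}$. After smoothing, we obtain a smooth vector field $Y$ without zeros on $\bR^d\setminus\{f<T\}$ that equals $\nabla f$ on the shell $\Sigma=\{T\leq f\leq T+1\}$ and equals $x$ for large $\abs{x}$.

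Let $X=\nabla\tilde f$ on $K$ and $X=(1+M)Y$ outside $\{f<T\}$. The two definitions agree on $\Sigma$. Put $\tilde F=F_{1_KW,X}$ on $\bR^d$. The field $Y$ has bounded derivatives and $\abs{Y}$ is bounded below. So \eqref{eq:cross} gives a constant $c'>0$ such that, for all large $M$,
\begin{equation}\label{eq:outside}
 \norm{\tilde F\psi}^2\geq c'M^2\norm{\psi}^2
\end{equation}
whenever $\psi\in C_c^\infty$ is supported outside $\{f\leq T\}$.

\emph{Step 3: gluing.} As in \cite{Bu,Fr}, we use a quadratic partition of unity. Choose smooth functions on $\bR^d$, independent of $M$, with $\eta_1^2+\eta_2^2=1$, such that $\eta_1$ is supported in the interior of $K$ and $\eta_2$ vanishes near $\{f\leq T\}$. Their gradients are supported in $\Sigma$. Since $\eta_1\nabla\eta_1+\eta_2\nabla\eta_2=0$,
\[
 \norm{\tilde F\psi}^2=\norm{\tilde F\eta_1\psi}^2+\norm{\tilde F\eta_2\psi}^2-\int_\Sigma\bigl(\abs{\nabla\eta_1}^2+\abs{\nabla\eta_2}^2\bigr)\abs{\psi}^2 .
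\]
Apply \eqref{eq:inside} to the first term and \eqref{eq:outside} to the second. For large $M$ the integral over $\Sigma$ is absorbed, and $\norm{\tilde F\psi}^2\geq\frac\delta2\norm{\psi}^2$ for all $\psi\in C_c^\infty(\bR^d;\Lambda^\ev)$. So $\tilde F$ has no even kernel. This is a contradiction, because $\ind\tilde F=N>0$ by Lemma~\ref{lem:index}.
\end{proof}

\begin{proof}[Proof of $3\Rightarrow2$ and of the last statement in Theorem~\ref{thm:ground}]
We check the hypotheses of Proposition~\ref{prop:kernel}. Since $u\in W^{2,p}_\loc$ with $p>d/2$, Sobolev embedding gives $\nabla f\in L^q_\loc$ for some $q>d$, and $f\in W^{2,1}_\loc$. The sublevel sets of $f$ are compact because $u$ tends to zero.

In setting (I), outside a compact set we have $V-E_0\geq c^2>0$ and $\Delta f\geq0$. So \eqref{eq:end} follows from \eqref{eq:riccati}.

In setting (II), Hopf's boundary lemma gives $\abs{\nabla f}\to\infty$ at $\partial\Omega$, and \eqref{eq:end} again follows from \eqref{eq:riccati}. To see that $\Omega$ is contractible we argue as in \cite{Sha}. For a generic linear function $\ell$, the function $f+\abs{x}^2+\ell$ is a proper Morse function on $\Omega$ that is bounded below. At each point its Hessian has at most one negative eigenvalue. Thus $\Omega$ has the homotopy type of a connected graph, and this graph is a tree since $H^1(\Omega;\bR)=0$.

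We obtain an even $\psi\neq0$ and even $\psi_n\in C_c^\infty$ with $\psi_n\to\psi$ and $F_{W,\nabla f}\psi_n\to0$. We may assume that $E(W,V)>-\infty$. Since $\cD_W$ is a sum of copies of $\pm D_W$, equations \eqref{eq:riccati} and \eqref{eq:square} give
\[
 \bigl(E(W,V)-E_0\bigr)\norm{\psi_n}^2+\int\ip{\psi_n,Q_f\psi_n}\leq\norm{F_{W,\nabla f}\psi_n}^2\longrightarrow0 .
\]
The integral is non-negative, so $E(W,V)\leq E_0$.

Suppose now that $f$ is strictly $2$-convex, that $N=1$ and that $E(A,V)=E_0$. Fatou's lemma gives $\ip{\psi,Q_f\psi}=0$ almost everywhere, so $\psi$ has degree zero. The equation $F_{A,\nabla f}\psi=0$ then says that $\phi=e^f\psi$ satisfies $\nabla\phi=iA\phi$. Hence $\abs{\phi}$ is a non-zero constant, and $\phi\in W^{1,q}_\loc$ is continuous. Locally $A$ is the gradient of the phase of $\phi$, so $\rd A=0$.
\end{proof}

\subsection{Rapidly oscillating fields}

\begin{proposition}\label{prop:necessary}
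In the settings \textup{(I)} and \textup{(II)}, if $f$ is not $2$-convex, then $E(A,V)>E_0$ for some $A\in C_c^\infty(\Omega;\bR^d)$.
\end{proposition}

\begin{proof}
The function $f$ is smooth outside a closed set of measure zero. After a rotation, there is thus a ball $O\subseteq\Omega$ near whose closure $f$ is smooth and $f_{11}+f_{22}\leq-\kappa<0$.

Let $\mu=u^2\,\rd x$. In this proof, norms, inner products and adjoints are those of $L^2(\mu)$, so that $\partial_j^*=-\partial_j+2\partial_jf$. Conjugation by $u$ turns $-\Delta+V-E_0$ into $L=\sum_j\partial_j^*\partial_j$. This operator has a bounded inverse on the functions of mean zero. On $O$ we have $[\partial_j,\partial_l^*]=2f_{jl}$.

\emph{Step 1: the second variation.} Take $A=s\phi\,\rd x_2$ with $s\in\bR$ and real $\phi\in C_c^\infty(O)$. Then
\[
 D_A^2=(-i\nabla-A)^2+s\sum_{j\neq2}i\gamma_j\gamma_2\,\partial_j\phi .
\]
After conjugation by $u$, the operator $D_A^2+V-E_0$ becomes $L+sP+s^2\phi^2$, where $P$ is of first order. Put $\delta_2=\partial_2^*$ and $T_2=-i$, and for $j\neq2$ put $\delta_j=\partial_j$ and $T_j=i\gamma_j\gamma_2$. For a constant spinor $\xi$ we have
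\[
 P\xi=\sum_j(\delta_j\phi)\,T_j\xi .
\]
The $T_j$ are unitary, and $T_j^*T_l+T_l^*T_j=0$ for $j\neq l$.

Assume that every $\delta_j\phi$ has mean zero. This is automatic for $j=2$, so it amounts to $d-1$ linear conditions. The compression of $P$ to $\ker L=S$ then vanishes. The second order perturbation matrix on $S$ is
\[
 \norm{\phi}^2-\sum_{j,l}\ip{\delta_j\phi,L^{-1}\delta_l\phi}\,T_j^*T_l .
\]
The inner products are real and symmetric in $j$ and $l$, so this matrix is the scalar
\[
 b(\phi)=\norm{\phi}^2-\sum_j\ip{\delta_j\phi,L^{-1}\delta_j\phi}.
\]
Analytic perturbation theory for the isolated eigenvalue $0$ \cite[Chapters II and VII]{Ka} gives $E(A,V)=E_0+b(\phi)s^2+o(s^2)$. It remains to make $b(\phi)$ positive.

\emph{Step 2: the choice of $\phi$.} Let $\phi=Lw$ with $w\in C_c^\infty(O)$. Then $\delta_j\phi=L\delta_jw+r_j$, where $r_j=[\delta_j,L]w$ has mean zero. The commutators are of first order, and $r_1=2\sum_lf_{1l}\partial_lw$. We have
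\[
 \ip{\delta_j\phi,L^{-1}\delta_j\phi}=\ip{\delta_j\phi,\delta_jw}+\ip{\delta_jw,r_j}+\ip{r_j,L^{-1}r_j}.
\]
Since $\sum_j\delta_j^*\delta_j=L+2f_{22}$, summation over $j$ gives
\begin{equation}\label{eq:second}
 b(\phi)=-2\ip{Lw,f_{22}w}-\sum_j\ip{\delta_jw,r_j}-\sum_j\ip{r_j,L^{-1}r_j}.
\end{equation}
For $g$ of mean zero, integration by parts and the spectral gap give $\abs{\ip{r_j,g}}\leq C\norm{w}\norm{\nabla g}$. So the last sum in \eqref{eq:second} is $O(\norm{w}^2)$.

Fix a $d$-dimensional space of real functions in $C_c^\infty(O)$. For each $k\geq1$ it contains an element $a$ with $\norm{a}=1$ such that $w=a\cos(kx_1)$ satisfies the $d-1$ linear conditions. All derivatives of $a$ are bounded uniformly in $k$. Therefore
\[
 Lw=k^2w+O(k),\qquad \partial_1w=-ka\sin(kx_1)+O(1),\qquad r_1=2f_{11}\partial_1w+O(1),
\]
while $\delta_jw=O(1)$ and $r_j=O(k)$ for $j\neq1$. Now \eqref{eq:second} gives
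\begin{align*}
 b(\phi)&=-2k^2\int a^2\bigl(f_{22}\cos^2(kx_1)+f_{11}\sin^2(kx_1)\bigr)\,\rd\mu+O(k)\\
 &=-k^2\int a^2(f_{11}+f_{22})\,\rd\mu+O(k)\geq\kappa k^2-O(k),
\end{align*}
which is positive for large $k$.
\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm:ground}]
The implication $2\Rightarrow1$ is immediate, and by Proposition~\ref{prop:necessary} the first statement implies that $f$ is $2$-convex. It remains to exclude $H^1(\Omega;\bR)\neq0$, which can occur only in setting (II). This is the Aharonov--Bohm mechanism of \cite{ASi}.

Choose a closed $1$-form $A$ on $\overline\Omega$ with a period outside $2\pi\bZ$, and extend it to a smooth compactly supported form on $\bR^d$. For $\psi\in C_c^\infty(\Omega;S)$,
\[
 \norm{D_A\psi}^2+\int(V-E_0)\abs{\psi}^2=\int\abs{(\nabla-iA)(\psi/u)}^2u^2 .
\]
The infimum $E(A,V)$ is attained in $H^1_0$. If it were at most $E_0$, a minimizer would satisfy $(\nabla-iA)(\psi/u)=0$, which the choice of period rules out. So $E(A,V)>E_0$.
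\end{proof}

\section{Dirac operators without spectral gaps}\label{sec:spectrum}

By (F1), Theorem~\ref{thm:spectrum} is a statement about the failure of coercivity at infinity. We show that coercivity fails on every large ball.

\begin{lemma}\label{lem:ball}
Assume that $W$ is odd, or that $d\equiv2\pmod4$ and $W$ is a real scalar function. Then every ball of radius $R$ contains the support of a non-zero $\psi\in H^1$ with $\norm{D_W\psi}\leq C_dR^{-1}\norm{\psi}$, where $C_d$ depends only on $d$.
\end{lemma}

\begin{proof}
We may assume that the ball is centered at the origin and that $W$ vanishes outside it. Put $\omega=16d/R^2$. We claim that there are an operator $\cD$ on forms, equal to a sum of copies of $\pm D_W$, and a form $\psi\in H^1$ of norm one such that
\begin{equation}\label{eq:trial}
 \norm{\cD\psi}^2+\omega^2\norm{\abs{x}\psi}^2\leq d\omega .
\end{equation}
If $W$ is odd, take $\cD=\cD_W$ and $\psi\in\ker F_{W,\omega x}$. Such a $\psi$ exists by Lemma~\ref{lem:index}, and \eqref{eq:square} gives \eqref{eq:trial}.

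In the other case we may take $N=1$, and we write $W=v$. Put $J=c_1\cdots c_d$. Since $d\equiv2\pmod4$, this is a real matrix with $J^*=J^{-1}=-J$. It anticommutes with the $c_j$ and commutes with the $\hc_j$ and with $\Gamma$. The matrices $J^{-1}c_j$ are skew-Hermitian and satisfy the same relations as the $c_j$. As $d$ is even, $\cD=J^{-1}\cD_0+v$ is therefore a sum of copies of $D_v$. Consider
\[
 F_s=\cD_0+svJ+\omega\hc(x),\qquad 0\leq s\leq1 .
\]
The operators $i\Gamma F_s$ are self-adjoint with compact resolvent, because $i\Gamma vJ$ is a symmetric, relatively compact perturbation of $i\Gamma F_0$. They anticommute with complex conjugation, so their spectra are symmetric about zero, including multiplicities. Their eigenvalues depend continuously on $s$. Hence the parity of $\dim\ker F_s$ is constant.

The kernel of $F_0$ has dimension one, so $\ker F_1$ contains a unit vector $\psi$. The matrix $\hc(x)J$ is skew-Hermitian, so $vJ$ does not contribute to the cross term in $\norm{(J\cD+\omega\hc(x))\psi}^2$. By \eqref{eq:cross} that cross term is at least $-d\omega$, and \eqref{eq:trial} follows.

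Finally, choose a cutoff $0\leq\eta\leq1$ that is supported in the ball, equals one for $\abs{x}\leq R/2$, and has $\abs{\nabla\eta}\leq3/R$. By \eqref{eq:trial},
\[
 \norm{(1-\eta)\psi}\leq\frac2R\sqrt{\frac d\omega}=\frac12,\qquad
 \norm{\cD\eta\psi}\leq\frac{4d+3}{R}.
\]
One of the spinor components of $\eta\psi$ has the required property, with $C_d=8d+6$.
\end{proof}

For odd $W$, Theorem~\ref{thm:ground} gives the best constant: the infimum of $\norm{D_W\psi}/\norm{\psi}$ over a ball is largest when $W=0$.

\begin{proof}[Proof of Theorem~\ref{thm:spectrum}]
The complement of a compact set contains balls of every radius. Under either hypothesis of Lemma~\ref{lem:ball}, the operator $D_W$ is therefore not coercive at infinity. By (F1) it is not left-Fredholm, so $0$ lies in its essential spectrum. This proves the first part. In the situation of the second part, Lemma~\ref{lem:ball} applies to $W-\lambda$ for every $\lambda\in\bR$, and hence $\Spec D_W=\bR$.
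\end{proof}

\end{document}
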